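# Unit Distances and Linear Factors in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study unit distances among $n$ points of $\mathbb R^k$, $k\ge 3$, for norms whose unit sphere lies on an algebraic hypersurface. For every $\epsilon>0$ we construct such norms, strictly convex and real analytic, that allow only $O(n^{1+\epsilon})$ unit distances, and we show that they are dense among all norms. The underlying estimate is valid in every characteristic.

## Introduction

Let $\|\cdot\|$ be a norm on $\mathbb R^k$ and let $P\subset\mathbb R^k$ be a set of $n$ points. Our subject is the number of unordered pairs $\mathbf p,\mathbf q\in P$ with
$$\|\mathbf p-\mathbf q\|=1.\tag{1}$$
We write $U(n)$ for the maximum of this number over all $P$. Erdős in [5] raised the problem for the Euclidean plane, where Spencer, Szemerédi and Trotter [14] later proved $U(n)=O(n^{4/3})$. That bound holds for all strictly convex planar norms, and Valtr [16] showed that one of them attains it. In the Euclidean plane it is now known that $U(n)$ is not $n^{1+o(1)}$ (see [2]), and a recent preprint [13] lowers the exponent $4/3$.

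The known upper bounds are much larger when $k\ge3$. For Euclidean three-space Zahl [18] obtained $O(n^{295/197+\epsilon})$, just under the exponent $3/2$. For $k\ge4$ a construction of Lenz (see [4, chap. 5]) gives $U(n)\gg n^2$, and it applies to every $\ell_p$ norm. Call a norm *semialgebraic* if its unit ball is a semialgebraic set. If the unit distance graphs of such a norm omit some complete bipartite graph, then a theorem of Fox, Pach, Sheffer, Suk and Zahl [7] gives
$$U(n)=O\big(n^{2-2/(k+1)+\epsilon}\big).$$

Matoušek [12] discovered that most planar norms, in the sense of Baire category, have far fewer unit distances than these bounds suggest. His result was later sharpened and extended to all dimensions in [3].

**Theorem (Alon, Bucić and Sauermann).** *For every $k\ge2$, all norms on $\mathbb R^k$ outside a meagre set satisfy $U(n)\le \frac k2\, n\log_2n$.*

By [9], no norm does asymptotically better. The proof of this theorem perturbs the unit sphere in more and more independent ways as $n$ grows, so it gives no information about families of norms with finitely many parameters. Matoušek asked about one such family, the $\ell_p$ planes. Adiprasito and Bucić [1] recently answered him by proving $U(n)=O(n\log^2n)$ for all but countably many $p$. Those norms are not semialgebraic, and Lenz's construction rules out an analogue for $k\ge4$. One is left with the following.

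**Question.** *Given $k\ge3$ and $\epsilon>0$, is there a semialgebraic norm on $\mathbb R^k$ with $U(n)=O(n^{1+\epsilon})$?*

We will show that there is. Given vectors $\mathbf a_1,\dots,\mathbf a_d$ with $k$ coordinates each in some field, put
$$F(\mathbf X)=\prod_{i=1}^d\big(1-(\mathbf a_i\cdot\mathbf X)^2\big).$$
We call the vectors *generic* if their $kd$ coordinates are algebraically independent over the prime field. When the vectors are real and $0<c<1$, put
$$B=\{\mathbf x\in\mathbb R^k:\ |\mathbf a_i\cdot\mathbf x|<1\text{ for all }i,\ \ F(\mathbf x)\ge c\}.$$
Throughout, $d_0(k)$ is a sufficiently large, effectively computable number depending only on $k$, and
$$\delta=d^{-1/(4k)}.$$

**Theorem 1.** *Let $k\ge3$, $d\ge d_0(k)$ and $0<c<1$, and let $\mathbf a_1,\dots,\mathbf a_d\in\mathbb R^k$ be generic. Then $B$ is the unit ball of a strictly convex semialgebraic norm with real analytic unit sphere, and for this norm*
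$$U(n)<2d\,n^{1+\delta}\qquad\text{for all }n\ge1.$$

Almost all choices of the $\mathbf a_i$, in the sense of Lebesgue measure, are generic. By the Lindemann–Weierstrass theorem, one specific choice is to take as coordinates the numbers $e^{\sqrt p}$, with $p$ running through the first $kd$ primes.

The bound in Theorem 1 depends neither on convexity nor on the real numbers. We deduce it from the following.

**Theorem 2.** *Let $k\ge3$ and $d\ge d_0(k)$. Let $\Omega$ be a field of any characteristic, let $\mathbf a_1,\dots,\mathbf a_d\in\Omega^k$ be generic, and let $c\in\Omega$ be non-zero. For all non-empty finite sets $P,Q\subset\Omega^k$, the number of $(\mathbf p,\mathbf q)\in P\times Q$ with*
$$F(\mathbf p-\mathbf q)=c\tag{1'}$$
*is less than $d\,(|P|+|Q|)^{1+\delta}$.*

**Corollary.** *For the norms in Theorem 1, any $n\ge2$ points of $\mathbb R^k$ determine at least $n^{1-\delta}/(8d)$ distinct distances.*

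*Proof.* There are at least $n^2/4$ pairs of points. Theorem 1, applied to dilates of the set, shows that each distance accounts for fewer than $2dn^{1+\delta}$ of them. ∎

For comparison, a cubical grid determines only $O(n^{2/k})$ Euclidean distances. (For distinct distances under semialgebraic norms in the plane, see [11].) We know of no earlier semialgebraic norm, in any dimension $k\ge3$, for which even $U(n)=O(n^{4/3})$ had been proved.

Some hypothesis on the $\mathbf a_i$ is necessary. Suppose $k=4$ and the $\mathbf a_i$ span $\mathbb R^4$, but each lies in one of two orthogonal planes. Each plane then contains an oval about the origin on which $F=\sqrt c$, and every point of one oval is at distance 1 from every point of the other. Nevertheless, the norms of Theorem 1 are plentiful.

**Theorem 3.** *Let $k\ge3$, let $\|\cdot\|_0$ be any norm on $\mathbb R^k$, and let $\epsilon>0$. There is a norm $\|\cdot\|$ as in Theorem 1 with $U(n)=O(n^{1+\epsilon})$ and $\|\mathbf x\|\le\|\mathbf x\|_0\le(1+\epsilon)\|\mathbf x\|$ for all $\mathbf x$.*

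The degree of our norms grows as $\epsilon$ decreases. We do not decide whether a single semialgebraic norm can have $U(n)=n^{1+o(1)}$.

Our method treats (1') as a Diophantine equation over a function field. At each place we sort the solutions according to which linear factor of $F$ is smallest, as is done for Thue equations (see [15, Lemma 2 and Theorem 1]). For Thue equations a $2\times2$ determinant limits how often two solutions can share a small factor. With more variables we use a resultant for this purpose. On the other hand, we show that if (1') has too many solutions, then at every place the large solutions with a common endpoint frequently share their small factor. The product formula makes these two conclusions incompatible. The product formula also figures in the Euclidean argument of [13], though we use no result from that paper.

## Linear Factors over a Function Field

This section supplies the arithmetic needed for Theorem 2. Fix data as in that theorem, write $\mathbb F$ for the prime field, and put $m=\lceil\sqrt d\,\rceil<d$. We may assume that $\Omega$ is finitely generated over $\mathbb F$.

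Adjoin to $\Omega$ independent indeterminates $t,z_1,\dots,z_d$, together with the coordinates of $m$ indeterminate vectors $\boldsymbol\gamma_1,\dots,\boldsymbol\gamma_m$ of length $k+1$. Call the resulting field $\Omega'$, and set
$$\boldsymbol\alpha_i=(\alpha_{i0},\dots,\alpha_{ik})=z_i(1,\mathbf a_i)\quad(i\le d),\qquad \boldsymbol\beta_i=\boldsymbol\alpha_i-t\boldsymbol\gamma_i\quad(i\le m).$$
Then $t$, the coordinates of the $\boldsymbol\beta_i$ and $\boldsymbol\gamma_i$ for $i\le m$, and the coordinates of the $\boldsymbol\alpha_i$ for $i>m$ are algebraically independent over $\mathbb F$. Extend them to a transcendence basis of $\Omega'$. Inside an algebraic closure of $\Omega'$, let $K_0$ be the algebraic closure of the field generated by the basis elements other than $t$. The compositum $K=K_0\Omega'$ is a finite extension of $K_0(t)$.

For each place $v$ of $K/K_0$ put $|x|_v=e^{-\operatorname{ord}_v(x)}$. These absolute values are non-archimedean, have residue field $K_0$, and satisfy the product formula. Let $\|\cdot\|_v$ be the corresponding supnorm. For a non-zero vector $\mathbf x$ put
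$$h(\mathbf x)=\sum_v\log\|\mathbf x\|_v\ge0,$$
and set $\nu=h((1,t))>0$.

Let $L_1,\dots,L_{2d}$ be the linear forms
$$\alpha_{i0}X_0\pm(\alpha_{i1}X_1+\cdots+\alpha_{ik}X_k),\qquad 1\le i\le d,$$
where both signs are listed even in characteristic 2. We call $i$ the *type* of these two forms, and write $\mathbf L_j$ for the coefficient vector of $L_j$. A form is *moving* if its type is at most $m$, and *fixed* otherwise.

A fixed form has $\|\mathbf L_j\|_v=1$ for all $v$. A moving form has $\|\mathbf L_j\|_v=\max\{1,|t|_v\}$, because $\boldsymbol\beta_i$ and $\boldsymbol\gamma_i$ are linearly independent over $K_0$. Once a place $v$ is given, we put $M_j=L_j/t$ if $L_j$ is moving and $|t|_v>1$, and $M_j=L_j$ otherwise. Thus the coefficient vector of each $M_j$ has supnorm 1.

By a *solution* we will mean a vector $\mathbf u=(1,u_1,\dots,u_k)\in K^{k+1}$ with
$$\prod_{j=1}^{2d}L_j(\mathbf u)=c',\qquad c'=c\,z_1^2\cdots z_d^2\neq0.$$
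If (1') holds, then $(1,\mathbf p-\mathbf q)$ is a solution. For a solution $\mathbf u$ define
$$\lambda_{j,v}(\mathbf u)=\log\frac{\|\mathbf L_j\|_v\|\mathbf u\|_v}{|L_j(\mathbf u)|_v}\ge0,\qquad \rho_v(\mathbf u)=\frac1{2d}\sum_{j=1}^{2d}\lambda_{j,v}(\mathbf u).$$
Then
$$\|\mathbf u\|_v=r_v\,e^{\rho_v(\mathbf u)},\qquad\text{where}\quad r_v=\Big(|c'|_v\Big/\prod_j\|\mathbf L_j\|_v\Big)^{1/(2d)}\tag{2}$$
does not depend on $\mathbf u$. The product formula gives
$$\rho(\mathbf u):=\sum_v\rho_v(\mathbf u)=h(\mathbf u)+\frac{m\nu}{d}>0.\tag{3}$$

Our first lemma uses a determinant built from spanning trees, a device familiar from rigidity theory (see [17]).

**Lemma 1.** *For each place $v$ there is a type $i_v$ with the following property. Let $I_0,\dots,I_k$ be disjoint sets of types, none containing $i_v$, and let $\mathcal T_0,\dots,\mathcal T_k$ be spanning trees on a finite set $W\subset K^{k+1}$. Let $R\ge0$. Suppose that for every $l$ and every edge $\mathbf x\mathbf y$ of $\mathcal T_l$ there is a form $M_j$ with type in $I_l$ and $|M_j(\mathbf x-\mathbf y)|_v\le R$. Then $\|\mathbf x-\mathbf y\|_v\le R$ for all $\mathbf x,\mathbf y\in W$.*

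*Proof.* Up to the signs in their definition, the forms $M_j$ of type $i$ have coefficients reducing modulo $v$ to a vector $\overline{\boldsymbol\alpha}_i\in K_0^{k+1}$. For $i>m$ this is $\boldsymbol\alpha_i$. For $i\le m$ it is $\boldsymbol\gamma_i$ if $|t|_v>1$, and it is $\boldsymbol\beta_i+\tau\boldsymbol\gamma_i$ if $t$ reduces to $\tau\in K_0$.

In the first case all coordinates of the $\overline{\boldsymbol\alpha}_i$ are algebraically independent over $\mathbb F$. In the second case these coordinates, together with $\tau$ and the coordinates of the $\boldsymbol\gamma_i$, generate a field of transcendence degree at least $(k+1)(d+m)$. By themselves they therefore generate a field of transcendence degree at least $(k+1)d-1$. In either case there is an $i_v$ such that the coordinates of the $\overline{\boldsymbol\alpha}_i$ with $i\ne i_v$ are algebraically independent.

We may assume $|W|\ge2$. Fix $\mathbf x_0\in W$ and regard the coordinates of the vectors $\mathbf x-\mathbf x_0$, for $\mathbf x\in W\setminus\{\mathbf x_0\}$, as unknowns. There are $(k+1)(|W|-1)$ of these. The edges of the trees give equally many linear forms $M_j(\mathbf x-\mathbf y)$ in the unknowns, with coefficients integral at $v$. The determinant of this system reduces to $\Phi\big((\overline{\boldsymbol\alpha}_i)_{i\neq i_v}\big)$ for a certain polynomial $\Phi$ with integer coefficients.

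Substitute the $l$-th standard basis vector for $\overline{\boldsymbol\alpha}_i$ whenever $i\in I_l$. The system then splits into $k+1$ blocks. Up to signs, each block is the incidence matrix of a tree with one vertex deleted, so $\Phi$ takes the value $\pm1$. Hence $\Phi$ is non-zero over $\mathbb F$, and by algebraic independence our determinant is a unit at $v$. The inverse matrix is therefore integral at $v$ (compare [15, Lemma 1]), so every unknown has absolute value at most $R$. ∎

**Lemma 2.** *Fix a place $v$. For every $\mathbf x\in K^{k+1}$ there are at most $2k+2$ indices $j$ with $|M_j(\mathbf x)|_v<\|\mathbf x\|_v$. For every solution $\mathbf u$ there is an index $j$ with*
$$|M_j(\mathbf u)|_v\le r_v\qquad\text{and}\qquad\lambda_{j,v}(\mathbf u)\ge\frac d{k+1}\,\rho_v(\mathbf u).\tag{4}$$

*Proof.* We may assume $\mathbf x\ne\mathbf 0$. Any $2k+3$ of the forms include $k+1$ forms of distinct types other than $i_v$. By Lemma 1 with $W=\{\mathbf 0,\mathbf x\}$, one of these has $|M_j(\mathbf x)|_v\ge\|\mathbf x\|_v$. This proves the first statement.

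It follows that at most $2k+2$ of the numbers $\lambda_{j,v}(\mathbf u)$ are non-zero. Their sum is $2d\rho_v(\mathbf u)$, so the largest satisfies the second inequality in (4). The largest is also at least the mean $\rho_v(\mathbf u)$, and by (2) this is the first inequality. ∎

The extent to which two solutions share a small factor at $v$ is measured by
$$\mu_v(\mathbf u,\mathbf u')=\max_{1\le j\le 2d}\min\{\lambda_{j,v}(\mathbf u),\lambda_{j,v}(\mathbf u')\}.$$
Trivially $\sum_v\mu_v(\mathbf u,\mathbf u')\le2d\rho(\mathbf u)$. We need to save a power of $d$.

**Lemma 3.** *There is a constant $c_1$, depending only on $k$, such that any two distinct solutions $\mathbf u,\mathbf u'$ satisfy*
$$\sum_v\mu_v(\mathbf u,\mathbf u')\le c_1d^{1-1/k}\big(\rho(\mathbf u)+\rho(\mathbf u')\big).$$

*Proof.* Both solutions have first coordinate 1, so they are linearly independent. Put $H=h(\mathbf u)+h(\mathbf u')$ and $\mu_{j,v}=\min\{\lambda_{j,v}(\mathbf u),\lambda_{j,v}(\mathbf u')\}$.

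We begin with the fixed forms. Let $J$ index the $d-m$ fixed forms with a given choice of sign, and put $D=\lceil kd^{1/k}\rceil$. There are at least $D^k/k!\ge d$ monomials of degree $D-1$ in $k+1$ variables. Evaluate any $|J|$ of them at the vectors $\mathbf L_j$, $j\in J$. The resulting determinant is a signed sum of distinct monomials in algebraically independent elements, so it is non-zero. Thus the evaluations at the $\mathbf L_j$ are linearly independent on forms of degree $D-1$.

Let $\mathcal V$ be the $K_0$-space of forms of degree $D$ that vanish at all $\mathbf L_j$, $j\in J$. We claim that $\mathcal V$ has no other common zero $\mathbf y$ in $\mathbb P^k(\overline K)$. If it did, there would be $\xi_j\in\overline K$ with
$$g(\mathbf y)=\sum_{j\in J}\xi_j\,g(\mathbf L_j)$$
for all forms $g$ of degree $D$ over $\overline K$. Choose a linear form $\ell$ that vanishes at $\mathbf y$ but at none of the $\mathbf L_j$. Taking $g=\ell g_0$, with $g_0$ arbitrary of degree $D-1$, shows that every $\xi_j$ is zero. Then every form of degree $D$ vanishes at $\mathbf y$, which is absurd.

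The equations $\mathbf u\cdot\mathbf Y=\mathbf u'\cdot\mathbf Y=0$ define a linear subvariety $Z\subset\mathbb P^k(\overline K)$ of dimension $k-2$. It contains no $\mathbf L_j$, since $L_j(\mathbf u)\ne0$. So, by the claim, the members of $\mathcal V$ vanishing on any given non-empty subvariety of $Z$ form a proper subspace. As $K_0$ is infinite, we can choose $g_1,\dots,g_{k-1}\in\mathcal V$ in succession so that each vanishes identically on no component of the intersection of $Z$ with the zero sets of its predecessors. These forms have no common zero on $Z$.

Let $\mathcal R(\mathbf X,\mathbf X')$ be the resultant, with respect to $\mathbf Y$, of
$$\mathbf X\cdot\mathbf Y,\quad\mathbf X'\cdot\mathbf Y,\quad g_1(\mathbf Y),\ \dots,\ g_{k-1}(\mathbf Y).$$
This polynomial has coefficients in $K_0$, is homogeneous of degree $D^{k-1}$ in each of $\mathbf X$ and $\mathbf X'$, and vanishes exactly when the $k+1$ forms have a common projective zero (see [10, chap. IX, §3]). In particular $\mathcal R(\mathbf u,\mathbf u')\ne0$.

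For each $j\in J$, the polynomial $\mathcal R$ vanishes on the linear space $L_j(\mathbf X)=L_j(\mathbf X')=0$, since there $\mathbf L_j$ is a common zero. So $\mathcal R$ lies in the ideal of $K_0[\mathbf X,\mathbf X']$ generated by $L_j(\mathbf X)$ and $L_j(\mathbf X')$. Scaling $\mathbf u$ and $\mathbf u'$ to have supnorm 1 at $v$, we obtain
$$\max_{j\in J}\mu_{j,v}\le D^{k-1}\log\big(\|\mathbf u\|_v\|\mathbf u'\|_v\big)-\log|\mathcal R(\mathbf u,\mathbf u')|_v.$$
The product formula now yields
$$\sum_v\max_{j\in J}\mu_{j,v}\le D^{k-1}H.\tag{5}$$

Next consider a moving form. Write it as $L_j=B_j+tC_j$, where $B_j$ and $C_j$ have coefficients in $K_0$, and put
$$\begin{aligned}\Delta_j&=B_j(\mathbf u)C_j(\mathbf u')-B_j(\mathbf u')C_j(\mathbf u)\\&=L_j(\mathbf u)C_j(\mathbf u')-L_j(\mathbf u')C_j(\mathbf u)\\&=t^{-1}\big(B_j(\mathbf u)L_j(\mathbf u')-B_j(\mathbf u')L_j(\mathbf u)\big).\end{aligned}$$
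Use the second expression when $|t|_v\le1$ and the third otherwise. This gives $|\Delta_j|_v\le\|\mathbf u\|_v\|\mathbf u'\|_ve^{-\mu_{j,v}}$. Hence $\sum_v\mu_{j,v}\le H$ whenever $\Delta_j\ne0$. In every case we have
$$\sum_v\mu_{j,v}\le\sum_v\lambda_{j,v}(\mathbf u)=h(\mathbf u)+\nu\le H+\nu.$$

Suppose $\Delta_j=0$ for a form of type $i$. Since $\mathbf u$ and $\mathbf u'$ are independent, this is a non-trivial polynomial relation among the coordinates of $\boldsymbol\beta_i$ and $\boldsymbol\gamma_i$ over the field $\mathbb F(\mathbf u,\mathbf u')$. Distinct types involve disjoint sets of coordinates, so each such type lowers the transcendence degree of all these coordinates over that field by at least one. The coordinates are independent over $\mathbb F$, and $\mathbb F(\mathbf u,\mathbf u')$ has transcendence degree at most $2k$. Hence there are at most $2k$ such types, and so at most $4k$ such forms.

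Using (5) for both signs and adding the contributions of the $2m$ moving forms, we find from (3) that
$$\sum_v\mu_v(\mathbf u,\mathbf u')\le(2D^{k-1}+2m)H+4k\nu\le\Big(2D^{k-1}+2m+\frac{2kd}m\Big)\big(\rho(\mathbf u)+\rho(\mathbf u')\big).$$
Since $D\le2kd^{1/k}$ and $\sqrt d\le m\le2\sqrt d$, we may take $c_1=2(2k)^{k-1}+2k+4$. ∎

## Proof of Theorem 2

Form a bipartite graph whose vertices are the points $(1,\mathbf p)$, $\mathbf p\in P$, and $(0,\mathbf q)$, $\mathbf q\in Q$, of $K^{k+1}$. Join $(1,\mathbf p)$ to $(0,\mathbf q)$ when (1') holds. Each edge $f$ then carries a solution $\mathbf u_f=(1,\mathbf p-\mathbf q)$, the difference of its endpoints. Distinct edges at a common vertex carry distinct solutions. We may assume that there is at least one edge.

Write $e(S)$ for the number of edges with both ends in a set $S$ of vertices. Following a standard device of extremal graph theory (compare [6]), choose a non-empty set $V$ of vertices that maximizes $e(V)/|V|^{1+\delta}$. Put $N=|V|$ and $E=e(V)$. From now on, edges and degrees refer to the graph induced on $V$. By maximality,
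$$e(S)\le E\,(|S|/N)^{1+\delta}\qquad\text{for all }S\subseteq V.\tag{6}$$
Taking $S=V\setminus\{\mathbf x\}$ gives
$$\deg\mathbf x\ge E/N\qquad\text{for all }\mathbf x\in V.\tag{7}$$

Our aim is to show that $E/N<d$. For each place $v$ put
$$\Sigma_v=\sum_{\mathbf x\in V}\frac1{\deg\mathbf x}\sum_{f\ne f'}\mu_v(\mathbf u_f,\mathbf u_{f'}),$$
where the inner sum is over ordered pairs of distinct edges at $\mathbf x$. Lemma 3 bounds $\sum_v\Sigma_v$ from above. To state a lower bound, set
$$\eta=\Big(\frac\delta{4d}\Big)^{1/\delta},\qquad T=\Big(\frac{2d}\eta\Big)^{2k+3},\qquad\kappa=4k+4+16(k+2)\log^2\big((k+2)T\big).$$
None of these depends on $N$.

**Proposition.** *Suppose $E/N\ge24\kappa/\delta$. Then for every place $v$,*
$$\Sigma_v\ge\frac{d\,\delta}{24(k+1)\kappa}\sum_f\rho_v(\mathbf u_f).$$

We prove this by means of three lemmas. The first is purely combinatorial. Its proof samples labels at random, in the manner used for hedge graphs in [8].

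**Lemma 4.** *Let $r\ge2$ be an integer, and let $\mathcal G$ be a finite multigraph without loops, having at most $T$ vertices and a label on each edge. Suppose there do not exist a set $W$ of at least two vertices and disjoint sets of labels $I_1,\dots,I_r$ such that, for each $l$, the edges inside $W$ with labels in $I_l$ connect $W$. Then each edge can be assigned to one of its endpoints so that the edges assigned to any one vertex carry at most $8r\log^2(rT)$ different labels.*

*Proof.* Put $b=\lceil4\log(rT)\rceil\le5\log(rT)$. We claim that every set $W$ of at least two vertices can be split into two non-empty parts so that the edges between the parts carry fewer than $rb$ labels.

Suppose some $W$ cannot. Place each label, independently and uniformly, in one of $rb$ boxes $(l,a)$, where $1\le l\le r$ and $1\le a\le b$. Fix $l$. Start with no edges on $W$, and at step $a$ add the edges inside $W$ whose labels lie in box $(l,a)$.

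Condition on the contents of the boxes already used, and suppose there are $q\ge2$ components. The edges joining any one component to the rest of $W$ carry at least $rb$ labels, and none of these labels has been used. Each lies in the next box with conditional probability at least $1/(rb)$, independently of the others. So the component remains unmerged at the next step with probability at most $(1-1/(rb))^{rb}<1/2$. If $q_0$ components remain unmerged, the new number of components is at most $q_0+(q-q_0)/2$. Its conditional expectation is therefore at most $3q/4$.

It follows that the expectation of $q-1$ is multiplied by at most $3/4$ at each step. After $b$ steps, $W$ is disconnected with probability at most $(3/4)^b(T-1)<1/r$. So with positive probability $W$ is connected for all $r$ values of $l$. This contradicts the hypothesis and proves the claim.

Now split the whole vertex set as in the claim, and assign each edge between the two parts to its endpoint in the smaller part, breaking ties arbitrarily. Repeat inside each part until only single vertices remain. A given vertex lies in the smaller part at most $\log_2T$ times. It thus receives at most $rb\log_2T\le8r\log^2(rT)$ labels. ∎

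For the next two lemmas fix a place $v$ and a real number $s\ge0$, and put $R=r_ve^s$. For each edge $f$ choose an index $j$ satisfying (4) for $\mathbf u_f$, and call it the *color* of $f$. The endpoints of an edge of color $j$ then satisfy
$$|M_j(\mathbf x-\mathbf y)|_v\le R.\tag{8}$$

The relation $\|\mathbf x-\mathbf y\|_v\le R$ is an equivalence relation on $V$, and we call its classes *balls*. An edge is *long* if it joins different balls. By (2), $f$ is long exactly when $\rho_v(\mathbf u_f)>s$. Let $X=X(s)$ be the number of long edges. Let $V_0$ be a ball with the most vertices, and put $V'=V\setminus V_0$ and $\sigma=|V'|/N$.

**Lemma 5.** *We have $\sigma E\le X/\delta$ and $\sum_{\mathbf x\in V'}\deg\mathbf x\le3X/\delta$.*

*Proof.* Every ball has at most $(1-\sigma)N$ vertices. Summing (6) over the balls gives
$$E-X\le E(1-\sigma)^\delta\le E(1-\delta\sigma),$$
which is the first inequality. Every edge from $V'$ to $V_0$ is long, and $e(V')\le\sigma E$ by (6). The sum of the degrees is therefore at most $X+2\sigma E\le3X/\delta$. ∎

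There are $2d$ colors in all. The next lemma shows that many long edges can be accounted for with far fewer colors at each vertex.

**Lemma 6.** *One can select at least $X/2$ long edges, and assign each to an endpoint in $V'$, so that the edges assigned to any one vertex have at most $\kappa$ colors.*

*Proof.* For each $j$, (8) defines an equivalence relation on $V'$. Call its classes *$j$-classes*. Call a class *heavy* if it has at least $\eta N$ vertices, and *light* otherwise. An edge of color $j$ with both ends in $V'$ lies inside a $j$-class. By (6), the light $j$-classes together contain at most $\eta^\delta\sigma E$ edges.

Discard every long edge that lies inside a light class of its own color. By Lemma 5, the number discarded is at most
$$2d\,\eta^\delta\sigma E=\tfrac12\delta\sigma E\le X/2.$$
We select all the other long edges and assign them in three stages.

First, assign each selected edge with an endpoint in $V_0$ to its other endpoint $\mathbf x\in V'$. Fix $\mathbf x_0\in V_0$. If the edge has color $j$, then (8) gives
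$$|M_j(\mathbf x-\mathbf x_0)|_v\le R<\|\mathbf x-\mathbf x_0\|_v.$$
By Lemma 2, $\mathbf x$ receives at most $2k+2$ colors at this stage.

Next, call a vertex of $V'$ *special* if its $j$-class is heavy for at least $2k+3$ indices $j$. Every remaining selected edge lies inside a heavy class of its own color. If such an edge has an endpoint that is not special, assign it to such an endpoint. Each vertex receives at most $2k+2$ further colors.

The selected edges still unassigned join special vertices in different balls. There are at most $2d/\eta$ pairs consisting of an index $j$ and a heavy $j$-class. If two vertices share their $j$-class for $2k+3$ indices $j$, they lie in the same ball by Lemma 2. Hence the special vertices occupy at most $(2d/\eta)^{2k+3}=T$ balls. Let $\mathcal G$ be the multigraph on these balls formed by the unassigned selected edges, and label an edge of color $j$ with the type of $L_j$.

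We check the hypothesis of Lemma 4 with $r=k+2$. Suppose a set of at least two balls were connected by each of $k+2$ disjoint sets of types. At least $k+1$ of these sets omit $i_v$. Choose a spanning tree for each of $k+1$ such sets, and choose one vertex from each ball. Inequality (8) remains true when the endpoints of an edge are replaced by the chosen vertices of their balls. By Lemma 1 the chosen vertices all lie within distance $R$ of each other. This is impossible, since they come from different balls.

Lemma 4 now assigns each edge of $\mathcal G$ to one of its two balls, and we assign the edge to its endpoint in that ball. There are two colors of each type, so each vertex receives at most $16(k+2)\log^2((k+2)T)$ colors at this last stage. The three stages together give at most $\kappa$ colors. ∎

*Proof of the Proposition.* Give weight $1/\deg\mathbf x$ to each ordered pair of distinct edges at a vertex $\mathbf x$. Let $w(s)$ be the total weight of the pairs with
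$$\mu_v(\mathbf u_f,\mathbf u_{f'})>\frac{ds}{k+1}.$$
By (4), this inequality holds for any two long edges of the same color. We will show that
$$w(s)\ge\frac{\delta X(s)}{24\kappa}\qquad\text{for all }s\ge0.\tag{9}$$

We may assume $X=X(s)>0$. Let $y(\mathbf x,j)$ be the number of edges of color $j$ assigned to $\mathbf x$ in Lemma 6. In the following, sums run over the pairs $(\mathbf x,j)$ with $y(\mathbf x,j)>0$. By Cauchy's inequality and Lemmas 5 and 6,
$$\frac{X^2}4\le\Big(\sum y(\mathbf x,j)\Big)^2\le\Big(\sum\deg\mathbf x\Big)\Big(\sum\frac{y(\mathbf x,j)^2}{\deg\mathbf x}\Big)\le\frac{3\kappa X}\delta\sum\frac{y(\mathbf x,j)^2}{\deg\mathbf x}.$$
Every degree is at least $24\kappa/\delta$, by (7) and the hypothesis. Therefore
$$w(s)\ge\sum\frac{y(\mathbf x,j)^2-y(\mathbf x,j)}{\deg\mathbf x}\ge\frac{\delta X}{12\kappa}-\frac{\delta X}{24\kappa},$$
which is (9). The Proposition follows on integrating, since
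$$\Sigma_v=\frac d{k+1}\int_0^\infty w(s)\,\mathrm ds\qquad\text{and}\qquad\int_0^\infty X(s)\,\mathrm ds=\sum_f\rho_v(\mathbf u_f).\qquad∎$$

*Proof of Theorem 2.* Implied constants here are effective and depend only on $k$. Since $\delta=d^{-1/(4k)}$, we have $\log T\ll\delta^{-1}\log d$, and so
$$\kappa/\delta\ll\delta^{-3}\log^2d=d^{3/(4k)}\log^2d.$$
We may therefore choose $d_0(k)$ so that every $d\ge d_0(k)$ satisfies
$$\frac{24\kappa}\delta\le d\qquad\text{and}\qquad\frac{d\,\delta}{24(k+1)\kappa}>4c_1d^{1-1/k}.\tag{10}$$

Suppose $E/N\ge d$. Then the Proposition applies at every place, and summing over the places gives
$$\sum_v\Sigma_v\ge\frac{d\,\delta}{24(k+1)\kappa}\sum_f\rho(\mathbf u_f).$$
On the other hand, an edge at $\mathbf x$ occurs in fewer than $2\deg\mathbf x$ ordered pairs at $\mathbf x$, and each edge has two endpoints. So Lemma 3 gives
$$\sum_v\Sigma_v\le4c_1d^{1-1/k}\sum_f\rho(\mathbf u_f).$$
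The sum over $f$ is positive by (3), so these two estimates contradict (10).

Thus $E/N<d$. By the choice of $V$, the number of edges in the original graph is at most
$$\frac E{N^{1+\delta}}\,(|P|+|Q|)^{1+\delta}<d\,(|P|+|Q|)^{1+\delta}.\qquad∎$$

## Proof of Theorems 1 and 3

*Proof of Theorem 1.* We may take $d_0(k)\ge k$. Then the generic vectors $\mathbf a_i$ span $\mathbb R^k$, so the open polytope
$$\Pi=\{\mathbf x\in\mathbb R^k:\ |\mathbf a_i\cdot\mathbf x|<1\text{ for all }i\}$$
is bounded. On $\Pi$ the function $\phi=-\log F$ is even and real analytic. It vanishes at the origin and tends to infinity at the boundary. Its Hessian is positive definite, because $-\log(1-z^2)$ has positive second derivative on $(-1,1)$ and the $\mathbf a_i$ span. In particular, the origin is its only critical point.

It follows that $B=\{\mathbf x\in\Pi:\phi(\mathbf x)\le-\log c\}$ is compact, symmetric and strictly convex, and has the origin in its interior. Its boundary is a real analytic hypersurface on which $F=c$. It is semialgebraic by definition.

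Thus $B$ is the unit ball of a norm for which (1) implies (1'). Apply Theorem 2 with $\Omega=\mathbb R$ and $Q=P$. Each unordered pair is counted twice there, so
$$U(n)<\tfrac12\,d\,(2n)^{1+\delta}\le2d\,n^{1+\delta}.\qquad∎$$

*Proof of Theorem 3.* Let $B_0$ be the unit ball of $\|\cdot\|_0$, and let $S$ be the boundary of $(1+\epsilon)B_0$. For each $\mathbf x\in S$ there is a vector $\mathbf a$ with $\mathbf a\cdot\mathbf x>1$ and $|\mathbf a\cdot\mathbf y|<1$ for all $\mathbf y\in B_0$. By compactness there are finitely many vectors $\mathbf a_1,\dots,\mathbf a_d$ with
$$\max_i|\mathbf a_i\cdot\mathbf y|<1\ \text{ on }B_0,\qquad\max_i|\mathbf a_i\cdot\mathbf x|>1\ \text{ on }S.$$
By repeating vectors we may assume that $d\ge d_0(k)$ and $d^{-1/(4k)}\le\epsilon$. Both displayed conditions survive a small perturbation, so we may also assume that the $\mathbf a_i$ are generic.

The polytope $\Pi$ is convex, contains $B_0$ and misses $S$. Hence it lies in $(1+\epsilon)B_0$. Choose $c\in(0,1)$ no larger than the minimum of $F$ on $B_0$. Then $B_0\subseteq B\subseteq(1+\epsilon)B_0$, and by Theorem 1 the norm with unit ball $B$ has the required properties. ∎
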